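\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{reslt}[lemma]{Result}
\newtheorem{coro}[lemma]{Corollary}
\newcommand{\proof}{\noindent{\em Proof: }}
\newcommand{\wbull}{\hfill$\Box$\medskip}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}
\title{On the classification of distance-regular graphs\\ with classical parameters and large diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a distance-regular graph with classical parameters $(D,b,\alpha,\beta)$, where $b\ge2$, $\alpha\ne0$, and $D$ exceeds an absolute constant. We show that $\Gamma$ is a Grassmann graph, a twisted Grassmann graph or a bilinear forms graph, with the following possible exceptions:
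\begin{itemize}
\item $b$ is a square, and the parameters have the form of those of a half dual polar graph or, asymptotically, of an alternating forms graph;
\item $b\le 3$, and $\beta$ is very close but not equal to $\alpha(b^D-1)/(b-1)$.
\end{itemize}
In particular, every bilinear forms graph of large diameter is characterized by its intersection numbers, and for large $D$ exactly two graphs have the intersection numbers of $J_q(2D+1,D)$.
\end{abstract}

\section{Introduction}

\noindent{\bf Results}

Put $[j]=1+b+\cdots+b^{j-1}$. A distance-regular graph of diameter $D$ has {\it classical parameters} $(D,b,\alpha,\beta)$ if
\[
c_i=[i](1+\alpha[i-1]),\qquad b_i=([D]-[i])(\beta-\alpha[i]).
\]
The Grassmann graph $J_q(n,D)$ has $b=\alpha=q$ and $\beta=q[n-D]$. The {\it bilinear forms graph} has as vertices the $D\times n$ matrices over $\mathbb F_q$, $n\ge D$, adjacent when their difference has rank $1$. It has $b=q$, $\alpha=q-1$ and $\beta=q^n-1$. The {\it twisted Grassmann graph} \cite{vDK} is defined from a hyperplane of $\mathbb F_q^{2D+1}$. Its vertices are the $(D+1)$-subspaces not in the hyperplane and the $(D-1)$-subspaces in it, with $x\sim y$ when $\dim x+\dim y-2\dim(x\cap y)=2$. It has the same parameters as $J_q(2D+1,D)$.

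\begin{theo}\label{main}
For every $c\ge1$ there is a number $D_0$, depending only on $c$, with the following property. If $\Gamma$ is a distance-regular graph with classical parameters $(D,b,\alpha,\beta)$, where $b\ge2$, $\alpha\ne0$ and $D\ge D_0$, then one of the following holds:
\begin{itemize}
\item[$(1)$] $\Gamma$ is a Grassmann graph;
\item[$(2)$] $\Gamma$ is a twisted Grassmann graph;
\item[$(3)$] $\Gamma$ is a bilinear forms graph;
\item[$(4)$] $b=p^2$, $\alpha=p^2+p$ and $\beta=p(p^{2D\pm1}-1)/(p-1)$ for an integer $p\ge2$;
\item[$(5)$] $b=p^2$, $\alpha=p^2-1$ and $|\beta/p^{2D\pm1}-1|<b^{-c}$ for an integer $p\ge2$;
\item[$(6)$] $(b,\alpha)\in\{(2,1),(2,2),(3,2)\}$ and $0<|\beta/(\alpha[D])-1|<b^{-c}$.
\end{itemize}
\end{theo}

Taking $c=1$ gives the following.

\begin{coro}\label{coro}
There is an absolute constant $D_0$ such that, for $D\ge D_0$ and every prime power $q$:
\begin{itemize}
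\item[$(1)$] the graph of bilinear $(D\times n)$-forms over $\mathbb F_q$ is characterized by its intersection numbers for every $n\ge D$;
\item[$(2)$] the only distance-regular graphs with the intersection numbers of $J_q(2D+1,D)$ are this graph and the twisted Grassmann graph.
\end{itemize}
Moreover, if $b\ge5$ is not a square, then the Grassmann, twisted Grassmann and bilinear forms graphs are the only graphs with classical parameters $(D,b,\alpha,\beta)$, $\alpha\ne0$ and $D\ge D_0$.
\end{coro}

Case (4) contains the half dual polar and Ustimenko graphs, and the halved graphs of the new bipartite graphs in \cite{QXGK}. Case (5) contains the alternating and quadratic forms graphs, for which $\beta=p^{2D\pm1}-1$. We do not determine the graphs in these two cases or the exact value of $\beta$ in (5), and we do not show that $p$ is a prime power. We expect case (6) to be empty, but do not prove this. The constant $D_0$ is not computed.

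\medskip
\noindent{\bf Motivation}

Bannai and Ito \cite{BI} asked for a classification of the $Q$-polynomial distance-regular graphs of large diameter. Apart from the polygons, the known examples have classical parameters or are derived from graphs that do. The case $b=1$ was settled by Terwilliger \cite[Theorem~6.1.1]{BCN}, and Weng \cite{Weng} largely settled $b<0$. For $b\ge2$ one has to find both the parameters that occur and the graphs that realize them. The twisted Grassmann graphs show that the answer includes graphs which are not vertex-transitive. Theorem \ref{main} addresses both tasks for $\alpha\neq0$. The case $\alpha=0$, that of the dual polar graphs, is not considered here. See \cite{DKT} for a survey.

\medskip
\noindent{\bf Previous works}

Metsch \cite{M95,M99} characterized $J_q(n,D)$ for $n\ge 2D+\max(6-q,2)$, and the bilinear forms graphs for $n\ge D+3$ ($n\ge D+4$ if $q=2$). Gavrilyuk and Koolen characterized $J_q(2D,D)$ for $D\ge9$ \cite{GK} and the graphs of square bilinear forms over $\mathbb F_2$ \cite{GKbil}. The graphs $J_2(2D+3,D)$ were treated in \cite{KLG}.

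For general classical parameters, $\alpha$ was bounded in \cite{KGLY}, and Lv and Koolen \cite{LK} determined the graphs for which $\beta/[D]$ is large (Result \ref{LK}). This leaves the range in which $\beta$ is comparable with $[D]$, and that range contains the twisted Grassmann, half dual polar and alternating forms graphs. Gavrilyuk and Vidali \cite{GV} recently excluded several families in it with $b=2$, among them $(D,2,1,2^D-2)$, which belongs to case (6).

\medskip
\noindent{\bf Outline of the proof}

As in \cite{GK}, we start from the Terwilliger polynomial and a Bose--Laskar type argument, and obtain large cliques. Here the local spectra are unknown, and they need not be the same at all vertices. In Section \ref{cliques} we give each clique a weight proportional to its size. Terwilliger's balanced set condition then shows that the cliques through a vertex behave like the points of a weighted projective geometry.

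In Section \ref{edges} we prove that, outside cases (4) and (5), almost every edge lies in exactly two large cliques. In Section \ref{local} we deduce the exact structure of one local graph. In Section \ref{global} we spread this structure over $\Gamma$ and identify the graph. For bilinear forms we use a theorem of Sprague, as Huang \cite{Huang} did. In the twisted case we reverse the switching found by Munemasa \cite{Mun}.

\section{Basic theory}

\subsection{Classical parameters}

Let $\Gamma$ have classical parameters $(D,q,\alpha,\beta)$ with $D\ge4$, $q\ge2$ and $\alpha\ne0$. Put $r=[D]$, $X=\beta$ and $Y=\alpha r$. Then
\[
k=XY/\alpha,\qquad a_1+1=X+Y-\alpha,\qquad k-b_i=[i](X+Y-\alpha[i]).
\]
The number $q$ is an integer \cite[Proposition~6.2.1]{BCN}. So is $(q+1)\alpha=c_2-q-1$, and it is positive because $c_3>0$. From $a_D\ge0$ we get $X\ge1+\alpha[D-1]$. Since $p^4_{22}=c_3c_4/c_2$ is an integer, $c_2$ divides $q^2(q+1)^2(q^2+1)[3]$.

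For $\partial(x,y)=i$, put $C(x,y)=\Gamma(x)\cap\Gamma_{i-1}(y)$ and $A(x,y)=\Gamma(x)\cap\Gamma_i(y)$. The next result is in \cite[Sections~4.4, 8.4]{BCN}. Its last part holds because the matrix $(q^{-\partial(x,y)})$ is a positive combination of $E_0$ and $E_1$.

\begin{reslt}\label{basic}
\begin{itemize}
\item[$(1)$] We have $\theta_1<k/q$. With $\gamma_j=1+\alpha[j]+q^j\beta$, the multiplicity of $\theta_i$, $2i\le D$, is
\[
f_i=\frac{\gamma_{D-2i}}{\gamma_D}\prod_{j=0}^{i-1}\frac{q[D-j](\beta-\alpha[j])\gamma_{D-j}}{[j+1](\beta-\alpha[j+1]+q^{j+1})(1+\alpha[D-j-1])}.
\]
\item[$(2)$] A clique has at most $X+1$ vertices. In case of equality, every vertex is at some distance $j<D$ from it, and is at distance $j$ from exactly $1+\alpha[j]$ of its vertices.
\item[$(3)$] There are vectors $\hat x$, $x\in\Gamma$, with $\langle\hat x,\hat y\rangle=q^{-\partial(x,y)}$.
\end{itemize}
\end{reslt}

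We need three results of Terwilliger: the balanced set condition \cite{Tbal}, a formula for triple intersection numbers \cite{Tkite}, \cite[Theorem~3.1]{GK}, and the Terwilliger polynomial \cite{GKpoly}, \cite[Theorem~3.3]{GK}.

\begin{reslt}\label{terw}
\begin{itemize}
\item[$(1)$] If $\partial(x,y)=i\ge1$, with $i\ge 2$ in the second equation, then
\begin{align}
\sum_{z\in A(x,y)}\hat z-\sum_{z\in A(y,x)}\hat z&=a_i\frac{[i-1]}{[i]}(\hat x-\hat y),\label{balA}\\
\sum_{z\in C(x,y)}\hat z-\sum_{z\in C(y,x)}\hat z&=q[i-2](1+\alpha[i-1])(\hat x-\hat y).\label{balC}
\end{align}
\item[$(2)$] Let $xzz'$ be a triangle, $\lambda=|\Gamma_2(x)\cap\Gamma(z)\cap\Gamma(z')|$ and $2\le i\le D$. The proportion of $\Gamma_i(x)\cap\Gamma_{i-1}(z)$ lying in $\Gamma_{i-1}(z')$ is $[i-1]\lambda/b_1$.
\item[$(3)$] Let $M-I$ be the adjacency matrix of a local graph. Every eigenvalue of $M$ lies in $[-q,0]$ or is at least $\rho:=\min(X,Y)-\alpha$.
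\end{itemize}
\end{reslt}

\subsection{Recognition theorems}

\begin{reslt}[\cite{LK}, Theorem 1]\label{LK}
If $\Gamma$ is neither a Grassmann graph nor a bilinear forms graph, then
\[
\beta<\tfrac{2q+4}{2q+3}\,r\max\{(q+2)(\alpha q+q+\alpha),\ (q+1)(q^2+q+2)-3\}.
\]
\end{reslt}

Suppose that all local graphs of a connected graph are $q$-clique extensions of non-degenerate grids, where $q\ge2$. Each $\mu$-graph is then the line graph of a triangle-free graph of valency $q+1$, and no local graph contains an induced $K_{1,3}$. So the Numata--Cohen--Cooperstein theorem \cite[Theorem~9.3.8]{BCN} gives the following, as in \cite[Section~5.2]{GK}.

\begin{reslt}\label{NCC}
In such a graph every $\mu$-graph has at least $(q+1)^2$ vertices. If equality always holds, then the graph is a Grassmann graph over $\mathbb F_q$.
\end{reslt}

A {\it subspace} of a partial linear space is a connected set of points containing every line that it meets twice. Its {\it dimension} is the least $j$ such that it is generated by a connected set of $j+1$ points. A {\it plane} is a subspace of dimension $2$.

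\begin{reslt}[\cite{Sprague}]\label{sprague}
Consider a finite connected partial linear space of dimension at least $3$. Suppose that every plane is a net, the intersection of two subspaces is connected, and two planes in a $3$-dimensional subspace never meet in exactly one point. Then it is an attenuated space, and so its point graph is a bilinear forms graph.
\end{reslt}

\subsection{Asymptotic conventions}

Suppose that Theorem \ref{main} fails for some $c$. Then there is a sequence of counterexamples with $D\to\infty$, in which $q$ may vary. From now on $\Gamma$ runs through this sequence, and a vertex or a clique means one chosen in each term.

A quantity is {\it bounded} if its absolute value is at most $q^C$ for some constant $C$. It is {\it negligible} if, for every $C$, its absolute value is eventually at most $q^{-C}$. It is {\it substantial} if it is positive and its inverse is bounded. {\it We write $O(f)$ and $o(f)$ for bounded and negligible multiples of $f$.} We write $f\approx g$ if $f-g$ is negligible, and {\it almost all} means all but a negligible proportion.

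We pass to subsequences freely, so that a non-negative quantity is either negligible or substantial. A statement proved for an arbitrary choice of vertices holds uniformly. In particular, an implication between exact properties of adjacent vertices may be iterated along paths of any length. Except in Proposition \ref{bil}, all distances considered are at most a constant.

By Result \ref{LK}, the numbers $\alpha$, $X/r$, $Y/r$ and $k/r^2$ are bounded and substantial, while $1/r$ is negligible.

\begin{lemma}\label{arith}
If $\alpha$ is an integer, then $\alpha\in\{q-1,q\}$.
\end{lemma}
\proof Suppose not, and put $\sigma=\alpha/(\alpha-q+1)$, $U=\sigma q^D$ and $V=\sigma(1+\beta(q-1)/\alpha)$. Since $\alpha=\sigma(q-1)/(\sigma-1)$ is an integer other than $q$, we have $\sigma\ne q^j$ for all $j\geq 1$. The number $\sigma$ has bounded height, $U$ and $V$ have bounded denominators, and $U/V$ is bounded and substantial. By Result \ref{basic}(1), for fixed $i$ the multiplicity $f_i$ is a non-zero rational number of bounded height times $F_i(U,V)/\prod_{j=1}^i(U-q^j)(V-q^j)$, where
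\[
F_i(u,v)=(uv-\sigma q^{2i})\prod_{j=1}^{i-1}(uv-\sigma q^j)\prod_{j=0}^{i-1}(u-\sigma q^j)(v-\sigma q^j).
\]
Put $h(u)=(u-\sigma)(u-\sigma q)$. Modulo $(u-q)(v-q)$ we have $F_1\equiv q(q-\sigma)(h(u)+h(v)-h(q))$. Hence $(U,V)$ is a zero of
\[
Q(u,v)=h(u)+h(v)-h(q)-\kappa(u-q)(v-q)
\]
for some $\kappa$ with bounded denominator. As $\kappa\approx U/V+V/U$, it is positive and has bounded height.

Fix $i$ large compared with the exponents bounding the heights of $\sigma$ and $\kappa$. Up to bounded factors, $V-q^i$ divides both $F_i(U,q^i)$ and $Q(U,q^i)$. It therefore divides the resultant of the non-zero polynomials $F_i(u,q^i)$ and $Q(u,q^i)$. This resultant is bounded, so it vanishes. Thus $Q(\lambda q^i,q^i)=0$ for some $\lambda=\sigma q^{-l}$ with $l\ge0$. Now
\[
Q(\lambda v,v)=(\lambda^2-\kappa\lambda+1)v^2+(\lambda+1)(\kappa q-\sigma-\sigma q)v+Q(0,0).
\]
If $|\kappa\lambda|\le1/2$, then $q^i$ is too large to be a root. So the height of $\lambda$ is bounded independently of $i$, and then $q^i$ can be a root only if all three coefficients vanish. As $\kappa>0$, we have $\lambda\ne-1$. It follows that $\kappa q=\sigma(q+1)$ and $0=Q(0,0)=q(\sigma^2-q)$. Hence $\sigma$ is an integer $p\ge2$, $q=p^2$, and $Q=(u-pv)(u-v/p)$. This is case (4) of Theorem \ref{main}, a contradiction.\wbull

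\section{Cliques and their weights}\label{cliques}

Two distinct maximal cliques share at most $c_2$ vertices. For a maximal clique $K$, put $s_K=|K|-1$ and define its {\it weight} by $w_K=s_K/(X+Y)$. Put $w_X=X/(X+Y)$ and $w_Y=1-w_X$.

\begin{lemma}\label{big}
A maximal clique $K$ either has bounded size or satisfies $\min(X,Y)-O(1)\le s_K\le X$. Each edge lies in boundedly many cliques of the second kind, and they contain all but boundedly many of its common neighbours.
\end{lemma}
\proof Let $x\in K$, $s=s_K$, and let $\chi_K$ be the characteristic vector of $K\setminus\{x\}$ in $\Gamma(x)$. By Result \ref{terw}(3), $M^2-\rho M$ is positive semidefinite. So $\rho s^2\le\|M\chi_K\|^2\le s^3+c_2s(X+Y)$, which gives the first claim.

By interlacing, a largest coclique among the common neighbours of an edge has at most $(q+1)^2$ vertices. Boundedly many common neighbours are adjacent to two of these vertices. Those adjacent to just one given vertex of the coclique are pairwise adjacent. This gives the second claim.\wbull

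From now on a {\it clique} is a maximal clique of the second kind. The cliques through an edge have total weight $1+O(1/r)$, and there are at least two of them. Up to a bounded factor, a vertex lies in $r$ cliques.

Let $P,Q$ be vertices or cliques, and let $g(P,Q)$ be the {\it largest} distance between a vertex of $P$ and a vertex of $Q$. For a vertex $x$ and a clique $K$ define
\[
\pi_x(P)=\{L\ni x: g(L,P)=g(x,P)\},\qquad \pr_K(P)=\{v\in K:g(v,P)<g(K,P)\},
\]
where $L$ runs over cliques, and put $t(y,K)=|\pr_K(y)|$. Each $\pr_K(P)$ lies in a set $C(x,y)$, and so is bounded.

For $z\sim x$, the set $\pi_x(z)$ consists of the cliques through $xz$. It is contained in $\pi_x(P)$ if $g(z,P)<g(x,P)$, and is disjoint from it if $g(z,P)>g(x,P)$. Call $z$ {\it exceptional for} $(x,P)$ if $g(z,P)=g(x,P)$ and $|\pi_x(z)\cap\pi_x(P)|\ne1$.

Let $\bar P$ be the average of $\hat v$ over $v\in P$. Relative to a base vertex $x$, put
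\[
P^\circ=\frac{q^{g(x,P)}\bar P-\hat x}{\sqrt{q-1}},\qquad \tilde z=z^\circ-\sum_{K\in\pi_x(z)}K^\circ\quad(z\sim x).
\]
Up to $O(1/r)$ we have $\langle P^\circ,Q^\circ\rangle=[g(x,P)+g(x,Q)-g(P,Q)]$. With the same error, the vectors $K^\circ$ with $K\ni x$ are orthonormal and orthogonal to $\tilde z$, and
\begin{equation}\label{tilde}
\langle\tilde z,P^\circ\rangle=[1+g(x,P)-g(z,P)]-|\pi_x(z)\cap\pi_x(P)|.
\end{equation}
For a set $F$ of cliques, let $w(F)$ be its total weight and put $\nu(F)=1+(q-1)w(F)$.

\begin{lemma}\label{flat}
The set $\pi_x(P)$ and the set of exceptional vertices for $(x,P)$ are bounded. Up to $O(1/r)$, the following hold for vertices $y,u$ and a clique $L$:
\begin{itemize}
\item[$(1)$] $w(\pi_x(y))=[\partial(x,y)]$;
\item[$(2)$] $q^{-\partial(x,u)}\nu(\pi_x(y)\cap\pi_x(u))=q^{-\partial(y,u)}\nu(\pi_y(x)\cap\pi_y(u))$;
\item[$(3)$] $w(\pi_x(L))=[i-1]+q^{i-1}w_L$, where $i=g(x,L)$.
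\end{itemize}
\end{lemma}
\proof The members of $\pi_x(P)$ lie in a set of $O(r)$ vertices. So there are boundedly many, and boundedly many vertices lie in two of them. Let $W$ be the set of exceptional vertices lying in none. A clique through $x$ meets $W$ in a bounded set, so $W$ induces a graph of bounded valency by Lemma \ref{big}. Thus $\sum_{z\in W}z^\circ$ has squared norm $O(|W|)$. Its inner product with $P^\circ$ is at least $|W|/2$, and hence $W$ is bounded.

It follows that $A(x,y)$ differs from the union of $\pi_x(y)$ by a bounded set, which gives (1). Taking the inner product of (\ref{balA}) with $\hat u$ gives (2). For (3), choose $y\in L\cap\Gamma_i(x)$. All but boundedly many $u\in L$ satisfy $\partial(x,u)=i$, $\pi_x(y)\cap\pi_x(u)=\pi_x(L)$ and $\pi_y(x)\cap\pi_y(u)=\{L\}$. Now apply (2).\wbull

Fix an edge $xz$. For a clique $K$ containing $z$ but not $x$, put $R(K)=\pi_x(K)\setminus\pi_x(z)$. Define $R(L)$ symmetrically for $L$ containing $x$ but not $z$. Then $L\in R(K)$ if and only if $K\in R(L)$, and $w(R(K))\approx qw_K$. For $y\in\Gamma(z)\cap\Gamma_2(x)$, call $u\in C(x,y)$ {\it opposite} if it is neither equal nor adjacent to $z$.

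\begin{lemma}\label{generic}
For every edge $xz$ and almost all $y\sim z$ the following hold, with $K$ running over $\pi_z(y)$.
\begin{itemize}
\item[$(1)$] $\pi_x(y)$ is the disjoint union of $\pi_x(z)$ and the sets $R(K)$.
\item[$(2)$] No $u\in C(x,y)$ is exceptional for $(x,z)$ or $(x,K)$. Hence, if $u$ is opposite, then $\pi_x(u)$ has exactly one member in each $R(K)$. If $u\sim z$ and $|\pi_x(u)|=2$, then $u$ lies in some $K$.
\item[$(3)$] The opposite vertices, the members of the sets $R(K)$, and the pairs taken from two different sets $R(K)$ avoid any prescribed sets of negligible density.
\end{itemize}
\end{lemma}
\proof Given $K\ni z$, only boundedly many $K'$ have $R(K)\cap R(K')\ne\emptyset$. An exceptional vertex for $(x,K)$ has boundedly many neighbours in $K$. So the disjointness in (1) and the first claim of (2) fail for only $O(r)$ vertices $y$. Comparing weights completes (1). Finally, a given opposite vertex or pair arises for $O(1)$ vertices $y$, and a given clique for $O(r)$.\wbull

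Put
\[
\Delta_K=(X-s_K)(s_K-Y),\qquad \alpha_K=\alpha+\frac{\Delta_K}k=\alpha\frac{w_K(1-w_K)}{w_Xw_Y},\qquad \eta_K=\frac{|\Delta_K|}{r^2}+\frac1r.
\]
By Lemma \ref{big}, $\alpha_K\ge\alpha-O(1/r)$. Call $K$ {\it extremal} if $\alpha_K\approx\alpha$. It is then {\it light} if $w_K\approx\min(w_X,w_Y)$, and {\it heavy} if $w_K\approx\max(w_X,w_Y)$.

\begin{lemma}\label{mom}
\begin{itemize}
\item[$(1)$] For $x\in K$ we have $\sum_{u\in\Gamma(x)\setminus K}(t(u,K)-1-\alpha)=\Delta_K$. For an edge $xz$ of $K$ and $i\ge2$, the mean of $t(y,K)-1$ over $\Gamma_i(x)\cap\Gamma_{i-1}(z)$ is $[i-1]\alpha_K+O(1/r)$.
\item[$(2)$] If $K$ is extremal, then $\alpha\in\{q-1,q\}$, and $t(y,K)=\alpha+1$ for all but $O(\eta_Kr^3)$ of the vertices $y$ with $g(y,K)=2$.
\item[$(3)$] If $g(y,K)=i\ge2$, then exactly $q^{i-2}t(y,K)+[i-2](1+\alpha[i-1])$ neighbours $z$ of $y$ have $g(z,K)=i-1$.
\item[$(4)$] An edge lies in at most $q+1$ cliques. In case of equality we call it {\rm full}; its cliques are then light, of weight $\approx1/(q+1)$.
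\end{itemize}
\end{lemma}
\proof (1) The first claim is a count of edges in $\Gamma(x)$. In Result \ref{terw}(2) we have $\lambda=X+Y-s_K+O(1)$ for all but boundedly many $z'\in K$, and this gives the second.

(2) Write $t=t(y,K)$, and let $\sum_i$ denote summation over all $y$ with $g(y,K)=i$. All equations in this paragraph hold up to $O(r^2)$. By (1),
\[
\textstyle\sum_2t=|K|k,\qquad \sum_2t(t-1)=|K|k\alpha_K,\qquad \sum_3t(t-1)=k(X+Y-|K|)/(\alpha+1),
\]
where the last equation uses $p^1_{23}=b_1b_2/c_2$. Counting the vertices at distance $2$ from both ends of an edge of $K$ gives
\[
\textstyle\sum_21+\sum_3t(t-1)=p^1_{22}=k(X+Y)/(\alpha+1).
\]
Hence $\sum_21=|K|k/(\alpha+1)$ and $\sum_2(t-\alpha-1)^2=|K|\Delta_K$. Since $(q+1)\alpha$ is an integer, $\alpha$ must be an integer. Lemma \ref{arith} now applies.

(3) Choose $x\in K\cap\Gamma_i(y)$. Choose $u\in K$ with $\partial(u,v)=g(v,K)$ for every vertex $v$ occurring in (\ref{balC}), and take the inner product with $\hat u$.

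(4) Let $z\in C(x,y)$ have $d$ neighbours in $C(x,y)$. The inner product of (\ref{balC}) with $\hat z$ shows that
\[
|C(y,x)\cap\Gamma_i(z)|=q^{i-2}\big(q+(q+1)\alpha[i-1]-d\big).
\]
This is non-negative. Averaging over $y$ as in (1), we get $\sum_{K\in\pi_x(z)}\alpha_K\le(q+1)\alpha+q/[i-1]+O(1/r)$ for each fixed $i$. So there are at most $q+1$ cliques, and in case of equality all are extremal. Three or more extremal cliques of total weight $\approx1$ are light.\wbull

Put $n(K,L)=|K\cap L|-1$. An edge is {\it plain} if it lies in exactly two cliques $K,L$, and we then call $K\cap L$ a {\it line}. By weights, all edges of a line are plain, and so are all edges of a heavy clique. A common neighbour of a plain edge that lies outside $K\cup L$ is called {\it extra}. If $n=n(K,L)$ and $e$ is the number of extra vertices, then
\begin{equation}\label{size}
s_K+s_L=X+Y-\alpha+n-e.
\end{equation}

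\begin{lemma}\label{line}
\begin{itemize}
\item[$(1)$] Let $xz$ be plain. Then $n+e\le q$, and every extra vertex is adjacent to the whole line. If $u,u'$ are extra and $xu,xu'$ are plain, then $x,u,u'$ lie on a line. The numbers $n',e'$ of that line satisfy $n'\le e$ and $n\le e'$.
\item[$(2)$] $\pr_K(P)$ contains every line that it meets twice.
\item[$(3)$] If $K\neq L$ share an edge, then $n(K,L)(1-w_L)\le qw_K+o(1)$. So $n(K,L)\le q$, with equality only for a line. Two cliques of weight $\approx1/(q+1)$ share at most two vertices.
\item[$(4)$] Suppose that $xz$ lies in a clique $K$ with $1/q-w_K$ substantial. If $g(z,P)=g(x,P)$, then $\pi_x(z)$ meets $\pi_x(P)$. In particular, every triangle on $xz$ lies in a clique.
\item[$(5)$] If $xz$ is full, then $z$ is not exceptional for any $(x,P)$.
\end{itemize}
\end{lemma}
\proof (1) For $u,v\in\Gamma(x)$ put $S_{uv}=|\pi_x(u)\cap\pi_x(v)|-M_{uv}$. The rows of $S$ have bounded support. By (\ref{tilde}), $qI-S$ is the Gram matrix of the vectors $\tilde u$, up to $O(1/r)$ in each entry.

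Put $\psi_u=\chi_{\{u\}}-\sum_{K\in\pi_x(u)}\chi_K/s_K$. Then $M\psi_u=-S\chi_{\{u\}}$ up to $O(1/r)$ in each entry. So $\|M\psi_u\|=O(1)$ and $\psi_v^\top M\psi_u=-S_{uv}+O(1/r)$. Since $M^2/\rho-M$ is positive semidefinite, the eigenvalues of a bounded principal submatrix of $S$ lie in $[0,q]$ up to a negligible error.

Now $S_{zz}=1$, so $n+e\le\sum_uS_{zu}^2\le q$. Also, if $S_{uu}=1$ and $S_{zu}=\pm1$, then the row of $u$ is $\pm$ the row of $z$. The remaining claims follow from this.

(2) By (1), three vertices of a line have $\lambda=0$ in Result \ref{terw}(2). So no vertex is nearer to two of them than to the third.

(3) Choose $y\in L\setminus K$ lying in no other clique that contains an edge of $K\cap L$. The sets $\pi_y(v)$, $v\in K\cap L$, lie in $\pi_y(K)$ and pairwise meet only in $L$. Compare weights.

(4) We may replace $P$ by a suitable vertex $y\in P$. Put $i=\partial(x,y)$, and suppose that the two sets are disjoint. Lemma \ref{flat}(2) gives $w(\pi_y(x)\cap\pi_y(z))\approx[i-1]$. So $\pi_y(x)\cup\pi_y(z)$ has weight $\approx[i]+q^{i-1}$. But it lies in $\pi_y(K)$, which has weight $\approx[i]+q^iw_K$.

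(5) We have $\|\tilde z\|\approx0$, so this follows from (\ref{tilde}).\wbull

For $g(y,K)=2$, call the pair $(y,K)$ {\it linear} if any two vertices of $\pr_K(y)$ lie in exactly one clique through $y$. Each edge of $K$ has boundedly many exceptional vertices, so for a given $K$ this fails for only $O(r^2)$ vertices $y$.

\section{The number of cliques through an edge}\label{edges}

In this section we prove the following.

\begin{prop}\label{typ}
We have $\alpha\in\{q-1,q\}$, and almost all edges are plain and lie in extremal cliques.
\end{prop}

\begin{lemma}\label{nofull}
The proportion of full edges is negligible.
\end{lemma}
\proof Suppose not. Consider the triples $(v,y,K)$ with $v\in K$ and $y\in\Gamma(v)\setminus K$. For a substantial proportion of them, $vy$ is full and $K$ is light. Almost all of these have $(y,K)$ linear and $|T|=\alpha+1$, where $T=\pr_K(y)$.

Let $\alpha\ge2$. For each $v'\in T\setminus\{v\}$, weights give $\pi_y(K)=\pi_y(v)\cup\pi_y(v')$. So for every further $v''\in T$, the edge $yv''$ lies in just two cliques: a light one through $v$ and a heavy one through $v'$. Thus $T\setminus\{v\}=K\cap L$ for a heavy clique $L$.

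By the Cauchy--Schwarz inequality, a substantial proportion of the quadruples $(v',K,L,L')$ with $K,L,L'\ni v'$ have $K$ light, $L\ne L'$ heavy, and $|K\cap L|=|K\cap L'|=\alpha$. Take $u\in K\cap L'\setminus\{v'\}$. Two heavy cliques share no edge, so $t(u,L)=\alpha$ whenever $(u,L)$ is linear. The triple $(v',u,L)$ determines the quadruple, and this contradicts Lemma \ref{mom}(2).

Let $\alpha=1$, so that $q=2$. Choose $v$ on substantially many full edges, such that $t(y,K)=2$ for almost all $y\sim v$ and light $K\ni v$. The sets $\pi_v(y)$ with $vy$ full form at least a constant times $r^2$ edge-disjoint triangles on $O(r)$ points. By the triangle removal lemma \cite{RS}, their union contains at least a constant times $r^3$ triangles $KK'K''$. If $K',K''\in\pi_v(y)$ and $K\notin\pi_v(y)$, then $t(y,K)\ge3$, a contradiction.\wbull

Fix $i\ge3$ and put $\phi=1+\alpha[i-1]$. For $\partial(x,y)=i$, let $B$ be the $(0,1)$-matrix with rows $z\in C(x,y)$ and columns $L\in\pi_y(x)$, where $B_{zL}=1$ if $g(z,L)=i-1$. Put $E=B-J/q$, with $J$ the all-one matrix. In estimates of the form $O(q^{ji})$ below, the implied exponent is independent of $i$.

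\begin{lemma}\label{bessel}
For almost all pairs $x,y$ at distance $i$:
\begin{itemize}
\item[$(1)$] no vertex of $C(x,y)$ is exceptional for $(x,P)$ with $P\in C(x,y)\cup\pi_y(x)$;
\item[$(2)$] the operator norm of $E$ is at most $q^i$;
\item[$(3)$] $\sum_{K\in\pi_x(y)}(t(y,K)-\phi)^2=O(q^{2i})$.
\end{itemize}
\end{lemma}
\proof (1) Fix $x$. There are $O(k_i/r)$ cliques $L$ with $g(x,L)=i$. An exceptional vertex for $(x,L)$ lies in $C(x,y)$ for only boundedly many $y\in L$. There are $O(k)$ pairs $z,z'$ with $z$ exceptional for $(x,z')$. By Result \ref{terw}(2), each lies in $C(x,y)$ for $O(k_i/(kr))$ vertices $y$.

(2) By Lemma \ref{nofull} we may assume that $\omega_z:=q+1-|\pi_x(z)|\ge1$ for all $z\in C(x,y)$. The following statements hold up to negligible errors. By (1) and (\ref{tilde}), the vectors $\tilde z/\omega_z$ are orthogonal, have norm at most $1$, and satisfy
\[
E_{zL}=\langle\tilde z/\omega_z,\ L^\circ-y^\circ/q\rangle.
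\]
The vectors $L^\circ-y^\circ/q$ have Gram matrix $q^{2i-2}I-(q-1)q^{-2}J$. This proves (2).

(3) By Lemma \ref{mom}(3), the column sums of $E$ are $q^{i-2}(t(x,L)-\phi)-\phi/q$. By (2), their squares add up to at most $q^{2i}c_i$. Now interchange $x$ and $y$.\wbull

\noindent{\em Proof of Proposition \ref{typ}:} Write $t_K=t(y,K)$ for $K\in\pi_x(y)$. We have $\sum w_K\approx[i]$ and $\sum w_Kt_K\approx c_i$. By Lemma \ref{mom}(1), the mean of $\sum w_K(t_K-\phi)^2$ over $y\in\Gamma_i(x)$ is
\[
c_i[i-1]\sum_{K\ni x}\frac{w_Ks_K}{k}(\alpha_K-\alpha)+o(1).
\]
Since $i$ is arbitrary, Lemma \ref{bessel}(3) shows that almost all cliques are extremal. In particular $\alpha\in\{q-1,q\}$.

By Lemma \ref{mom}(2), the vertices of almost every path $x\sim z\sim y$ have $\alpha|\pi_z(x)|$ common neighbours, and by symmetry $\alpha|\pi_z(y)|$. So almost all pairs of incident edges lie in equally many cliques. Since $\theta_1<k/2$, either almost all edges are plain or almost none are.

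Suppose the latter. Then almost all edges lie in $m+1$ light cliques, where $2\le m<q$ and $\max(X,Y)/\min(X,Y)\approx m$. We show that $q=m^2$ and $\alpha=q-1$. This is case (5) of Theorem \ref{main}, which gives the required contradiction.

\medskip
{\it Step 1: $q=m^2$.} Take $x,y$ as in Lemma \ref{bessel}, with $|\pi_x(z)|=m+1$ for all $z\in C(x,y)$. Let $N$ be the incidence matrix of $C(x,y)$ against $\pi_x(y)$. The off-diagonal entries of $N^\top N$ are $0$ or $1$, so $N^\top N-\phi I$ has Frobenius norm $O(q^i)$. The matrix $N$ maps the characteristic vector of $\pi_x(L)$ to $\mathbf 1+mB_{\cdot L}$. Hence the columns of $E$ lie in the column space of $N$, and $(NN^\top-\phi I)E$ has Frobenius norm $O(q^{2i})$. With $\lambda_{KL}=(N^\top B)_{KL}/\phi$, this and Lemma \ref{bessel}(3) give
\begin{equation}\label{ms}
\sum_{z,L}\Big(\sum_{K\in\pi_x(z)}\lambda_{KL}-B_{zL}-\frac mq\Big)^2=O(q^{2i}).
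\end{equation}
We have $\lambda_{KL}=0$ unless $K\in\pi_x(L)$. So the terms with $B_{zL}=0$ give
\[
\sum_L\sum_{K\in\pi_x(L)}(t_K-\phi\lambda_{KL})(\lambda_{KL}-m/q)^2=O(q^{2i}).
\]
Thus, apart from $O(q^i)$ pairs with $K\in\pi_x(L)$, the number $\lambda_{KL}$ is within $q^{-3}$ of $m/q$ or of $1$. The discarded pairs affect $O(q^{2i})$ terms of (\ref{ms}), whereas $B$ has at least $q^{3i}/O(1)$ ones. For large $i$, some term with $B_{zL}=1$ is therefore unaffected and smaller than $q^{-6}$. It follows that $1+m/q$ is a sum of $m+1$ numbers from $\{m/q,1\}$. As $m\ge2$, all of them equal $m/q$, and so $q=m^2$.

\medskip
{\it Step 2: $\alpha\ne q$.} Suppose that $\alpha=m^2$. For almost all $(y,K)$ with $g(y,K)=2$, the sets $K\cap L$ with $L\in\pi_y(K)$ cover each of $m^2+1$ points $m+1$ times, and each pair of them once. There are at most $m^2+m+1$ such sets. Hence their non-zero sizes $h$ satisfy $\sum(h-m)^2\le m^2-m+1$. In particular no set contains all the points, and so $h\le m+1$.

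By averaging, choose $x$ such that almost all edges at $x$ lie in $m+1$ light cliques, $t(u,K)=\alpha+1$ for almost all $u\sim x$ and $K\ni x$, and the following holds. Over pairs $K,L\ni x$, the number $h=|K\cap L|$ is almost always at most $m+1$, and
\begin{equation}\label{hm}
(m+1)\cdot\mathrm{mean}\,\frac{(h-m)^2}h\le\frac{m^2-m+1}{m^2+1}+o(1).
\end{equation}
Put $s=\min(X,Y)$. There are $(m+1)s/m+o(r)$ cliques through $x$. Let $W$ be the matrix $(n(K,L))$ with zero diagonal, and put $G=\frac{m^2}{m+1}J-W$. Almost all row sums of $W$ are $ms+o(r)$. Summing $t(u,K)-1$ over $u\in L$ gives $(W^2+sW)_{KL}=\alpha s+o(r)$ for almost all $K,L$. So $G^2-sG$ has Frobenius norm $o(r^2)$. Hence $G/s$ is at negligible Frobenius distance from an orthogonal projection, say of rank $\mu$.

The entries $G_{KL}=\frac1{m+1}-(h-m)$ have mean $\approx0$ and mean square $\approx\mu m^2/(m+1)^2$. They cannot be near zero, so $\mu\ge1$. By (\ref{hm}), $1+\mu m^2<(m+1)^2$, so $\mu=1$. Thus $(m+1)G_{KL}\approx\xi_K\xi_L$ for suitable numbers $\xi_K$ and almost all pairs.

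These entries are congruent to $1$ modulo $m+1$, and are almost always at least $-m$. So, up to a common sign, almost all $\xi_K$ are $\approx1$ or $\approx-m$, in the ratio $m:1$. Then $h=m,\ m+1,\ 1$ in the ratio $m^2:2m:1$. The left side of (\ref{hm}) is now $\approx\frac{2m}{(m+1)^2}+\frac{(m-1)^2}{m+1}$. This is $7/9>3/5$ for $m=2$, and it exceeds $1$ for $m\ge3$.\wbull

\section{Local graphs of $\Gamma$}\label{local}

Call $x$ a {\it grid vertex} if $X\ge Y$ and $\Gamma(x)$ is the $\alpha$-clique extension of the $(r\times X/\alpha)$-grid. It then lies in $r$ {\it rows} with $s_K=X$ and in $X/\alpha$ {\it columns} with $s_K=Y$.

Call $x$ a {\it twisted vertex} if $\alpha=q$, $X=q[D+1]$, and the following hold.
\begin{itemize}
\item The cliques through $x$ are $r$ rows with $s_K=X-1$, $qr$ {\it ordinary} columns with $s_K=Y+1$, and one {\it special} column with $s_K=Y$.
\item Each row meets each ordinary column in a line of size $q+1$, and the special column in a line of size $q$.
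\item Each of the remaining $r$ neighbours of $x$ lies in the special column and in $q$ ordinary ones. Each ordinary column contains one of these neighbours.
\end{itemize}

\begin{prop}\label{one}
$\Gamma$ has a grid vertex or a twisted vertex.
\end{prop}

\begin{lemma}
If $X=Y$, then every vertex $x$ is a grid vertex.
\end{lemma}
\proof All weights are $\approx1/2$. For $y\in\Gamma_2(x)$, the $2(q+1)$ numbers $t=t(y,K)$ with $K\in\pi_x(y)$ have sum $2c_2$. Hence $\sum_Kt(t-1-\alpha)\ge0$. For a fixed $K\ni x$, summing Lemma \ref{mom}(1) over all base points in $K$ gives
\[
\sum_{y\in\Gamma_2(x),\ g(y,K)=2}t(t-1-\alpha)=(s_K-\alpha)\Delta_K-\sum_{u\in\Gamma(x)\setminus K}(t(u,K)-1-\alpha)^2.
\]
As $\Delta_K=-(X-s_K)^2$, we always have $s_K=X$ and $t(u,K)=\alpha+1$. Thus every edge at $x$ has $n\le\alpha$, and (\ref{size}) gives $n=\alpha$ and $e=0$. The cliques meeting a fixed $K\ni x$ in a line through $x$ therefore partition $\Gamma(x)$, and so do the other cliques through $x$. These two partitions form the grid.\wbull

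Assume from now on that $X\ne Y$. In the {\it balanced} case $w_X\approx w_Y$, all edges are plain, and $\alpha\ge3$ because case (6) is excluded. Otherwise $w_X-w_Y$ is substantial, since heavy cliques exist and $s_K\le X$.

Call a vertex $x$ {\it good} if almost all its edges are plain, lie in extremal cliques, and have $n=\alpha$. {\it At a good vertex almost all edges have $e=0$.} For $\alpha=1$ this is Lemma \ref{line}(4). For $\alpha\ge2$, let $u$ be extra for an edge with $n=\alpha$. By Lemma \ref{line}(1), $xu$ is not plain or has $n=1$. There are $o(k)$ such $u$, and each is extra for boundedly many edges at $x$.

\subsection{Rows and columns}

For almost all $(y,K)$ with $g(y,K)=2$, the sets $\pi_y(v)$ with $v\in\pr_K(y)$ are $\alpha+1$ pairs of extremal cliques, any two of which have one common member. They do not form a triangle, by weights in the unbalanced case and because $\alpha\ge3$ in the balanced case. So for almost all such $(y,K)$:
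\begin{equation}\label{std}
\pr_K(y)\mbox{ is a line }K\cap L\mbox{ of size }\alpha+1,\mbox{ with }y\in L.
\end{equation}
Call a vertex $v$ of an extremal clique $K$ {\it irregular for} $K$ if $t(y,K)\ne\alpha+1$ for more than $\eta_K^{1/4}k$ vertices $y\in\Gamma(v)\setminus K$, and {\it regular} otherwise. By Lemma \ref{mom}(2), there are $O(\eta_K^{3/4}r)$ irregular vertices. So only $o(\eta_Kr^2)$ lines of $K$ contain two of them.

By averaging, we can fix a good vertex $x_0$ with the following properties.
\begin{itemize}
\item[(T1)] Property (\ref{std}) holds for almost all $K\ni x_0$ and $y\sim x_0$.
\item[(T2)] For almost all $y\in\Gamma_2(x_0)$, property (\ref{std}) holds for every $K\in\pi_{x_0}(y)$.
\item[(T3)] For almost all $K\ni x_0$, only $o(\eta_Kr)$ lines of $K$ through $x_0$ contain two vertices irregular for $K$.
\end{itemize}

\begin{lemma}\label{rc}
Let $x=x_0$ or, in the unbalanced case, let $x$ be any good vertex. The cliques through $x$ split into $r+o(r)$ heavy {\rm rows} and $X/\alpha+o(r)$ light {\rm columns}, and each plain edge at $x$ lies in one row and one column.
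\end{lemma}
\proof In the unbalanced case it suffices to show that every $K\ni x$ is extremal. If $K$ is not, then it shares no edge with a heavy clique, and almost all its edges at $x$ lie in at least two further cliques, all light. So $1-w_K\ge2w_Y-o(1)$, and Lemma \ref{line}(3) gives $n(K,L)\le q/2\le\alpha$ for every light $L$. Then $t(u,K)\le\alpha+1$ for almost all $u\sim x$, and $K$ is extremal by Lemma \ref{mom}(1).

In the balanced case, we claim that three cliques $K,K',K''$ cannot pairwise meet in lines through $x$ if $|K\cap K'|\ge4$. Take $v\in K\cap K''$ and $u\in K'\cap K''$, both different from $x$. The vertices of $K\cap K'$ are common neighbours of $u$ and $v$, and lie on distinct lines of $K$ through $v$. But the two cliques through $uv$ account for at most two such lines, and the extra vertices for at most one.

Choose an edge at $x$ whose two cliques satisfy (\ref{std}) for almost all $y\sim x$. For each of the two, take the cliques meeting it in a line of size $\alpha+1$ through $x$. These two families are disjoint by the claim, and each covers almost all of $\Gamma(x)$. After discarding $o(r)$ members, each member has $n=\alpha$ with almost all members of the other family.

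Any $K\ni x$ meets a substantial part of one family in lines. By the claim, it meets no member of the other family in a line, and we assign it to that other family. Its numbers $n(K,L)$ against the first family have mean $\approx\alpha$ and maximum at most $\alpha+1$. Up to negligible errors, at least half of them are at least $\alpha$, and at least three quarters are positive. By the claim, no two cliques assigned to the same family meet in a line.\wbull

At such a vertex $x$, almost all pairs of a row $H$ and a column $L$ have $n=\alpha$ and $e=0$. By (\ref{size}), there are $s,s'$ with $s+s'=X+Y$ such that almost all rows have $s_H=s$ and almost all columns have $s_L=s'$. We call a row or column {\it typical} if it has this size and has $n=\alpha$ with almost all cliques of the other kind. All typical cliques have
\[
\Delta_K=\Delta:=(X-s)(X-s')=ss'-XY\ge0.
\]
Let $Z$ be the set of $z\sim x$ with $xz$ not plain. If $Z\ne\emptyset$, then $X/Y\approx m$ for an integer $m$ with $2\le m\le q$, and each $z\in Z$ lies in $m+1$ columns. Call a column {\it special} if a substantial part of it lies in $Z$. For every row and every non-special column, the mean of $n$ against the cliques of the other kind is $\approx\alpha$. If $L$ is special, then for almost all $z\in Z\cap L$ the other columns through $z$ are typical.

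\subsection{Edges that are not plain}

\begin{lemma}\label{mq}
If $x=x_0$ and $Z\ne\emptyset$, then $m=q$.
\end{lemma}
\proof Suppose that $2\le m<q$. We first prove a closure property for almost all pairs $L,L'$ of columns; the same proof applies to rows. Given boundedly many $P$ with $g(x,P)=2$, there is a set $\ell\ni L,L'$ of $q+1$ columns such that each $\pi_x(P)$ containing two members of $\ell$ contains $\ell$.

By (T1), almost all pairs in $L\times L'$ have $2\alpha<c_2-1$ common neighbours in $\Gamma(x)$. So they have a common neighbour $y'\in\Gamma_2(x)$, which almost always satisfies (T2) and has $C(x,y')\cap Z=\emptyset$. Then $C(x,y')$ is the edge set of an $(\alpha+1)$-regular bipartite graph on $q+1$ rows and a set $\ell$ of $q+1$ columns. A given row occurs for only $O(r)$ of these $y'$. So we may assume that these rows lie in no $\pi_x(P)$ and contain no exceptional vertex for any $(x,P)$. Since $q+1\ge4$, any three members of $\ell$ meet the line $\pr_H(y')$ for one of these rows $H$. Lemma \ref{line}(2), applied to $\pr_H(P)$, gives the closure property.

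Choose $z\in Z$ in at least two non-special columns, and let $y\sim z$ be as in Lemma \ref{generic}. Suppose that two of the sets $R(K)$, $K\in\pi_z(y)$, contain cliques of the same kind. The corresponding $\ell$ lies in $\pi_x(y)$ and meets each $\pi_x(K)$ at most once. This is impossible, as $|\pi_z(y)|\le m+1\le q$. So $zy$ is plain, one set $R(K)$ consists of rows, and the other of columns.

Let $K$ run over the cliques through $z$ for which $R(K)$ consists of rows, and $H$ over the rows. Counting neighbours gives $\sum w_K=\sum w_H+o(r)$. Summing $w_Kw_H$ over the pairs with $H\in R(K)$ gives $\sum w_K^2=\sum w_H^2+o(r)$. Since $w_K\le w_X\approx w_H$, almost all these $K$ are heavy.

Thus, for almost all $H$, the set $R(H)$ consists of $q$ heavy cliques. They cover $\pr_H(z)\setminus\{x\}$, and each meets $H$ at most once. So $t(z,H)-1\le q$. But the mean of $t(z,H)-1$ is at least $2\alpha-o(1)$, and $2\alpha>q$.\wbull

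In the rest of this subsection, $X/Y\approx q$ and $x$ is any good vertex. Lemma \ref{line}(4) applies to all edges at $x$ and all edges of a row. For a typical row $H$ we have $n(H,L)\in\{0,\alpha+s_L-s'\}$. So a non-special column is either typical, or has $s_L=s'+1$ and $\alpha=q-1$. By Lemma \ref{line}(5), the cliques through any full edge satisfy
\begin{equation}\label{fullsize}
\textstyle\sum s_L=X+Y-\alpha+q.
\end{equation}

\begin{lemma}\label{fz}
Let $z\in Z$ lie in a column $L^*$ and in $q$ further columns, all typical. Define $R$ using the edge $xz$.
\begin{itemize}
\item[$(1)$] Let $H$ be a row having $n=\alpha$ with these $q$ columns. Then all edges from $z$ to $H$ are full, and $\pi_z(H)$ consists of light cliques. If $t(z,H)\ge q^2+q$, then all of them meet $H$.
\item[$(2)$] The following holds for all but $o(r^2)$ pairs of a row $H$ and a column $L$ with $n(H,L^*)+n(L,L^*)<\alpha+q$. We have $R(L)=\{K\}$ with $K$ heavy, $R(K)$ consists of $q^2$ columns, some $y\in K$ has $\pi_x(y)=\pi_x(K)\cup\{H\}$, and $n(H,L^*)$ is determined by $K$.
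\end{itemize}
\end{lemma}
\proof (1) The set $T=\pr_H(z)$ has $t=1+q\alpha+n(H,L^*)\ge q^2-q+1$ vertices. It is closed under lines, and each of its lines lies in a light clique through $z$. Each $v\in T\setminus\{x\}$ is off some line of $T$ of size $\alpha+1\ge q$, and so is on at least $q$ lines of $T$. Hence $zv$ is full. By the Cauchy--Schwarz inequality, at least $t(q+1)^2/(t+q)$ light cliques through $z$ meet $T$. This number exceeds $q^2+q-1$, and it exceeds $q^2+q$ if $t\ge q^2+q$. Now use $w(\pi_z(H))\approx(q^2+q+1)/(q+1)$.

(2) Take $u\in H\cap L\setminus\{x\}$. For almost all pairs $H,L$, the vertices $x,z,u$ have $q\alpha+n(H,L^*)+n(L,L^*)$ common neighbours. By assumption this is less than $c_2-1$, so $u$ is opposite for some $y\sim z$. We may assume that $y$ satisfies Lemma \ref{generic}. Then $zy$ lies in two cliques, $K'\in R(H)$ and $K\in R(L)$. By (1), $K'$ is light, so $R(K')=\{H\}$. Hence $K$ is heavy and $R(L)=\{K\}$. By (1) and Lemma \ref{generic}(3), $R(K)$ contains no row.

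The members of $\pi_x(y)$ cover exactly $k-b_2$ neighbours of $x$. Of these, $s-(q^2+q)\alpha-n(H,L^*)$ are not covered by $\pi_x(K)$. This gives the last claim.\wbull

\begin{lemma}\label{tw}
No $z\in Z$ lies only in typical columns. If there is a special column, then $x$ is a twisted vertex.
\end{lemma}
\proof Suppose that all columns through $z$ are typical. Then $z$ has $o(r)$ neighbours in $Z$, so in Lemma \ref{fz}(2) we can take $H$ typical and $C(x,y)\cap Z=\{z\}$. Thus $t(y,H)=c_2-1\ge q^2+1$. Some $v\in\pr_H(y)$ is on $q+1$ lines of this set: otherwise all its lines have size $q+1$, and then any point off a line is such a vertex. So $vy$ is full. Comparing (\ref{fullsize}) for $vy$ and $xz$, and using (\ref{size}), we get $t(y,H)=1+(q+1)\alpha<c_2-1$, a contradiction.

Let $L^*$ be special, and put $f=|Z\cap L^*|/r$. Take $z\in Z\cap L^*$ as in Lemma \ref{fz}. The proportion of columns with $n(L,L^*)=1$ is $\approx f$, and the mean of $n(H,L^*)$ is $\approx\alpha-f$. If $1-f$ were substantial, Lemma \ref{fz}(2) with $n(L,L^*)=0$ would make $n(H,L^*)$ the same integer for almost all $H$. This is impossible, so $f\approx1$.

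A substantial proportion of the rows now have $n(H,L^*)<\alpha$. So for almost all $L$ we have $R(L)=\{K\}$ with $K$ heavy, and every column in $R(K)$ meets $L^*$ in a vertex of $Z$. By Lemma \ref{line}(5), $|K\cap L^*|\ge q+1$. As $z$ and $K$ vary, Lemma \ref{mom}(2) for $L^*$ gives $\alpha=q$. The inequality in Lemma \ref{fz}(2) then always holds. Hence $n(H,L^*)=q-1$ for almost all $H$, and $s_{L^*}=s'-1$.

Suppose that $L^{**}$ is another special column. Choose $z'\in Z\cap L^{**}$, not adjacent to $z$, whose other columns $L_1,\dots,L_q$ satisfy $t(z,L_j)=2$ and $R(L_j)=\{K_j\}$, with $K_j$ heavy and $L^{**}\notin\pi_x(K_j)$. By Lemma \ref{line}(5) the $K_j$ are distinct. The vertices $x,z,z'$ have at most $2q+1<c_2-1$ common neighbours, so some $y\in\Gamma_2(x)$ is adjacent to $z$ and $z'$. By Lemma \ref{line}(5), $\pi_z(y)\subseteq\{K_1,\dots,K_q\}\cup R(L^{**})$. Since $w(R(L^{**}))\approx q/(q+1)$, some $K_j$ contains $y$, and so $zy$ lies in a light clique. Lemma \ref{line}(4), with $P=L_1,\dots,L_q$, then puts $y$ in every $K_j$. This contradicts the weights.

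Since $\alpha=q$, all rows and all columns other than $L^*$ are typical. So $Z\subseteq L^*$ and $|Z|=r+o(r)$. If there are $a$ rows, then $as=k-|Z|$ and $s'\le qa+1$. Hence
\[
(X-s)(X-s')=ss'-qk\le s-q|Z|.
\]
Both $X-s'$ and $s-q|Z|$ equal $(q^2-q)r+o(r)$, so the integer $X-s$ is at most $1$. It is not $0$, by Result \ref{basic}(2), because $t(z,H)>q+1$. Thus $s=X-1$ and $s'=Y+1=[D+1]$, and (\ref{fullsize}) gives $X=q[D+1]$. From $as+|Z|=r(s+1)$ we get $a=|Z|=r$. The column sizes $s_L$ add up to $k+qr$, so there are $[D+1]$ columns. Every row must then meet every column in a line, and $x$ is twisted.\wbull

\subsection{Proof of Proposition \ref{one}}

Let $x=x_0$. By Lemmas \ref{mq} and \ref{tw}, we may assume that no column is special, and that each $z\in Z$ lies in a column with $s_L=s'+1$.

Each clique through $x$ has $n\ge\alpha$ with some typical clique. By (\ref{size}) and $n+e\le\alpha+1$, its size differs from the typical size by at most $1$. So all lines through $x$ have $n-e\ge\alpha-2$. We claim that no edge at $x$ has an extra vertex and no clique is smaller than typical. If $\alpha=1$ or $Z\neq\emptyset$, this follows from Lemma \ref{line}(4). Otherwise, a smaller clique has a line with $(n,e)=(\alpha,1)$. Lemma \ref{line}(1) then gives a line with $n'-e'\le1-\alpha<\alpha-2$, which is impossible. So $n-e\ge\alpha$ always, and $e=0$.

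Call a clique through $x$ {\it oversized} if it is larger than typical, and let $h$ be the number of such cliques. Put $\eta=\Delta/r^2+1/r$. We show that $h=o(\eta r)$.

Let $L$ be oversized, of either kind, so that $\alpha=q-1$. Almost every $v\in L$ is regular for $L$ and lies on a line $H\cap L$ of size $q+1$ through $x$, with $H$ typical. Suppose that such a $v$ is also regular for $H$. For almost all $y\sim v$, the vertices $x,v,y$ have $2\alpha<c_2-1$ common neighbours, and $C(x,y)\cap Z=\emptyset$. By Lemma \ref{generic}, $vy$ lies in exactly two cliques $K,K'$, and these cover $\pr_H(y)\cup\pr_L(y)$. As there are no extra vertices at $x$, we may assume that $K\cap H=\pr_H(y)$ and $K'\cap L=\pr_L(y)$. By weights, both are lines.

Equation (\ref{size}) now gives $s_K+s_{K'}\le X+Y-1$. So $vy$ has $n\le\alpha$, with equality only if $e=1$. There are at most $s_Hs_L/\alpha^2=k/\alpha+o(k)$ pairs $K,K'$. Hence almost all edges at $v$ have $(n,e)=(\alpha,1)$. Then $v$ is good, and this is a contradiction.

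So almost all $v\in L$ are irregular for the corresponding $H$. Each oversized clique therefore gives a line through $x$ with $q\ge2$ irregular vertices in a substantial proportion of the typical cliques. By (T3), $h=o(\eta r)$.

In the first sum of Lemma \ref{mom}(1) for a typical row, a positive term comes only from a vertex of an oversized column. Hence $\Delta=O(rh)=o(\Delta+r)$. It follows that $\Delta=o(r)$, and then that $h=o(1)$. So $h=0$ and $Z=\emptyset$. For every row, all terms of that sum are now non-positive, while $\Delta\ge0$. Thus $\Delta=0$, $\{s,s'\}=\{X,Y\}$, and $n(H,L)=\alpha$ for all rows and columns. So $x$ is a grid vertex.\wbull

\section{Main result}\label{global}

\subsection{The Grassmann and bilinear forms graphs}

\begin{lemma}\label{spread}
Every neighbour of a grid vertex is a grid vertex.
\end{lemma}
\proof Let $x$ be a grid vertex and $y\in\Gamma_2(x)$. By Lemma \ref{line}(1), $C(x,y)$ meets each line through $x$ at most once. So it is the edge set of a bipartite graph $G_y$ on rows and columns. By Result \ref{basic}(2), $G_y$ has $q+1$ rows, each of degree $\alpha+1$. By weights it has at most $q+1$ columns, so their degrees $t$ satisfy $\sum t(t-1)\ge\alpha c_2$. The total of these sums over all $y$ is $k(Y-\alpha)(X-\alpha)=\alpha c_2k_2$. Hence $G_y$ is always $(\alpha+1)$-regular, with vertex set $\pi_x(y)$.

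Let $z\sim x$ lie in the row $H$ and the column $L$, and let $K$ contain $z$ but not $x$. Choose $y\in K\cap\Gamma_2(x)$ adjacent to no exceptional vertex for $(x,K)$. An edge of $G_y$ has both ends in $\pi_x(K)$ if it belongs to $K$, and exactly one end otherwise. So $t(x,K)=(\alpha+1)|\pi_x(K)|-c_2$ is a multiple of $\alpha+1$. Therefore $K\cap\Gamma(x)$ consists of $\alpha+1$ vertices of $H$ or of $L$. The graph $G_y$ stays connected when a vertex is deleted. So in the first case $\pi_x(K)$ consists of $H$ and all columns of $G_y$. Then $w_K\approx w_Y$, and $K\cap H$ is a line. We call these cliques $K$, and $L$ itself, the columns at $z$. The second case is symmetric and defines the rows at $z$.

Every edge at $z$ now lies in one row and one column. The lines of $H$ and $L$ through $z$ have $n=\alpha$ and $e=0$. By (\ref{size}), rows have $s_K=X$ and columns have $s_K=Y$. Every line through $z$ thus has $n=\alpha+e$, while $n\le\alpha$ by Result \ref{basic}(2). So $z$ is a grid vertex.\wbull

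\begin{prop}\label{bil}
If $\Gamma$ has a grid vertex, then it is a Grassmann graph or a bilinear forms graph.
\end{prop}
\proof All vertices are grid vertices. If $\alpha=q$, apply Result \ref{NCC}. Let $\alpha=q-1$, and put $N=X+1$.

We first name rows and columns consistently. If $X>Y$, sizes do this. Let $X=Y$ and $\partial(x,y)=i\ge2$. Then $C(y,x)$ meets $[i]$ rows and $[i]$ columns at $y$, each in $q^{i-1}$ vertices. By Result \ref{terw}(2) it meets each line through $y$ at most once, so it is connected. These rows and columns cover $k-b_i$ neighbours of $y$, and hence cover $A(y,x)$. So every closed walk decomposes into triangles. Each triangle lies in a clique, and therefore a consistent naming exists.

We check the conditions of Result \ref{sprague} for the space of vertices and rows. For any vertices $x,u$, let $\rho_x(u)$ be the set of the $[\partial(x,u)]$ rows through $x$ that meet $C(x,u)$.

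\medskip
{\it Nets.} Let $H,H'$ be rows through $x$. Counting the edges between them shows that exactly $X(X-\alpha)$ vertices $y\in\Gamma_2(x)$ have $H,H'\in\rho_x(y)$. By the proof of Lemma \ref{spread}, $\rho_x$ is constant on $K\setminus\Gamma(x)$ for each $K\in\rho_y(x)$. Two steps along such rows reach at least $(X-\alpha)^2$ vertices, which is more than half. So all these $y$ have the same set $\rho_x(y)$.

These vertices and the $q+1$ rows of $\rho_x(y)$ form a set $Q$ of $N^2$ vertices, each on at least $q+1$ rows inside $Q$. A vertex off a row has at most $q$ neighbours on it. Counting the edges leaving a row now shows that $Q$ is a net of degree $q+1$. It is generated by $H$ and $H'$. The nets through $x$ make the set of rows through $x$ into a linear space $\Pi_x$, with $q+1$ points on each line.

\medskip
{\it Subspaces.} For a set $F$ of $[j]$ rows through $x$, put
\[
\xi(x,F)=\sum_{H\in F}\hat H-N[j-1]\hat x,\qquad\mbox{where }\hat H=\sum_{v\in H}\hat v.
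\]
By Result \ref{basic}(2), for every vertex $u$,
\begin{equation}\label{xi}
\langle\xi(x,F),\hat u\rangle=Nq^{-\partial(x,u)-1}\big(1+(q-1)|F\cap\rho_x(u)|\big)+[j](1-1/q).
\end{equation}
If $F$ is the set of rows of a net $Q$ through $x$, this has the same value for all $x,u\in Q$. As $\xi(x,F)$ lies in the span of the $\hat u$ with $u\in Q$, it is a vector $\xi_Q$ independent of $x\in Q$.

Suppose that $F\not\subseteq\rho_x(u)$ for such an $F$ and some vertex $u$. Then a neighbour of $x$ in $Q$ is farther from $u$, and comparing (\ref{xi}) at the two vertices gives $|F\cap\rho_x(u)|\le1$. So each $\rho_x(u)$ is a subspace of $\Pi_x$. Any three rows lie in some $\rho_x(u)$ with $\partial(x,u)=3$: given $y\in\Gamma_2(x)$ and $H\notin\rho_x(y)$, take $u$ in a member of $\pi_y(H)\setminus\pi_y(x)$. Such a subspace is a projective plane. Hence $\Pi_x$ is a projective space with $[D]$ points.

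For a subspace $F$ of $\Pi_x$ with $[j]$ points, put $S(x,F)=\{u:\rho_x(u)\subseteq F\}$. This is the set on which (\ref{xi}) is largest, and it contains all geodesics from $x$ to its vertices. Let $z\in H\in F$. The $[j-1]$ nets $Q$ through $H$ that belong to $F$ define a set $F_z$ of $[j]$ rows through $z$, and
\[
\xi(x,F)=\textstyle\sum_Q\xi_Q-([j-1]-1)\hat H=\xi(z,F_z).
\]
By (\ref{xi}), $1+(q-1)|F_z\cap\rho_z(u)|$ is always a power of $q$. So $F_z$ is a subspace of $\Pi_z$, and $S(z,F_z)=S(x,F)$. By induction along geodesics, $S(x,F)$ is a geodetically closed subspace of the space of vertices and rows.

Conversely, a subspace containing two intersecting rows contains their net. So every subspace through $x$ is some $S(x,F)$, and it has dimension $j$ when $|F|=[j]$. The conditions of Result \ref{sprague} follow, since $S(x,F)\cap S(x,F')=S(x,F\cap F')$ and $\Pi_x$ is projective.\wbull

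\subsection{The twisted Grassmann graphs}

Suppose that the set $\cA$ of twisted vertices is not empty. Let $\cB$ be the set of vertices joined to $\cA$ by a full edge.

\begin{lemma}\label{AA}
If $x\in\cA$ and $xv$ is plain, then $v\in\cA$. Moreover, $\cA\cap\cB=\emptyset$.
\end{lemma}
\proof Let $xv$ lie in the row $H$ and the column $L$, and suppose first that $L$ is ordinary. For almost all $y\sim v$ we have $C(x,y)\cap Z=\emptyset$, and the cliques through $vy$ cover the $d$ common neighbours of $x,v,y$. Each of these cliques meets $\Gamma(x)$ inside $H$ or inside $L$. So $d\le q|\pi_v(y)|<c_2-1$. By Lemma \ref{generic}, $vy$ is plain, and hence $d\le2q$.

The mean of $d$ is $\approx2q$. So almost always both cliques meet $H$ or $L$ in $q+1$ vertices, and they are extremal by Lemma \ref{line}(3). Almost all edges at $v$ thus lie on $k/q+o(k)$ lines, each with $n\le q$. Hence $v$ is good. Since $\Delta_H>0$, Lemma \ref{mom}(1) shows that some edge at $v$ is not plain. By Lemma \ref{tw}, $v\in\cA$.

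Let $L$ be special, and take $z\in Z$. The set $\pr_H(z)$ has $q^2+q$ vertices, and at most $q+1$ of its lines pass through $v$. One of these has size $q+1$, so it is not $H\cap L$. Its other vertices are in $\cA$, and the first case applies to them and $v$.

Finally, by Lemma \ref{fz}(1), each $z\in Z$ is on more than $r$ full edges. So $z\notin\cA$.\wbull

Thus a heavy clique meeting $\cA$ lies in $\cA$. A light clique meeting $\cA$ is either ordinary, with one vertex in $\cB$, or special, with $r$ vertices in $\cB$. Its other vertices are in $\cA$.

\begin{lemma}
Every vertex lies in $\cA\cup\cB$, and $\cB$ induces $J_q(2D,D-1)$.
\end{lemma}
\proof Let $xz$ be full with $x\in\cA$, let $L^*$ be the special column at $x$, and let $K$ contain $z$ but not $x$. If $R(K)$ contains a row, then by Lemma \ref{fz}(1) $K$ is light and meets $\cA$, and $R(K)$ is just that row.

Otherwise $\pi_x(K)$ consists of $h\le q^2+q+1$ columns, and $h\equiv1\pmod q$ by Lemma \ref{line}(5). For a row $H$, the set $\pr_H(K)$ has $qh$ vertices and properly contains $\pr_H(z)$. Join a vertex of the difference to the $q^2+q$ vertices of $\pr_H(z)$. The resulting lines are distinct and lie in $\pr_H(K)$. At most one has size $q$, and the others have size $q+1$. Hence $qh\ge q(q^2+q)$, and so $h=q^2+q+1$. Thus $K$ is heavy and $|K\cap L^*|=q+1$.

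Every edge at $z$ therefore lies in a light clique meeting $\cA$, which proves the first claim. An edge $zz'$ within $\cB$ lies in a special clique. Taking $x$ in that clique shows that the other clique through $zz'$ is heavy. We have also seen that each heavy clique through $z$ meets each special clique through $z$ in $q+1$ vertices, and there are no extra vertices. By (\ref{size}), these heavy cliques have $s_K=X$.

So $\cB$ is locally the $q$-clique extension of the $([D-1]\times[D+1])$-grid. It is connected, since the neighbours in $\cB$ of a vertex of $\cA$ are pairwise adjacent, and adjacent vertices of $\cA$ have a common neighbour in $\cB$. Now apply Result \ref{NCC}.\wbull

\begin{prop}\label{twisted}
If $\Gamma$ has a twisted vertex, then it is a twisted Grassmann graph.
\end{prop}
\proof Identify $\cB$ with the set of $(D-1)$-subspaces of $W=\mathbb F_q^{2D}$. The special cliques correspond to the $D$-subspaces $S$ of $W$. Each consists of the hyperplanes of $S$ and a set $C_S$ of $q^D$ vertices, and the sets $C_S$ partition $\cA$.

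Let $x\in C_S$ have a neighbour in $C_{S'}$, where $S'\ne S$. The two lie in an ordinary clique, whose vertex in $\cB$ is $z=S\cap S'$. The edge $xz$ lies in $q$ ordinary cliques. By Lemma \ref{line}(3), each meets $C_{S'}$ at most once. So $x$ has at most $q$ neighbours in $C_{S'}$.

A row $H$ at $x$ meets $[D+1]$ sets $C_{S'}$, in $q$ vertices each, and any two of these $S'$ meet in a hyperplane. No vertex of $\cB$ is adjacent to all of $H$. So these $S'$ are the hyperplanes of a $(D+1)$-subspace $U(H)$. By the previous paragraph, $H\mapsto U(H)$ is a bijection from the $r$ rows at $x$ to the $(D+1)$-subspaces containing $S$. Hence $x$ has exactly $q$ neighbours in $C_{S'}$ whenever $\dim(S\cap S')=D-1$.

Form a graph $\Gamma'$ by replacing $\cB$ with the Grassmann graph $\cB'$ on the $(D+1)$-subspaces $U$ of $W$, and joining $U$ to $C_S$ when $S\subset U$. This graph is locally the $q$-clique extension of the $([D]\times[D+1])$-grid:
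\begin{itemize}
\item At $x\in\cA$, the vertex $U(H)$ completes the intersection of the row $H$ with the special column.
\item At $U\in\cB'$, the columns are the sets $C_S\cup\{U':U'\supset S\}$ with $S\subset U$. The rows are the cliques $H$ with $U(H)=U$, and the sets of hyperplanes of the $(D+2)$-subspaces of $W$ containing $U$.
\end{itemize}

The graphs $\Gamma$ and $\Gamma'$ are cospectral. Indeed, a polarity of $W$ intertwines their adjacency matrices on the functions that are constant on each $C_S$, and the two matrices agree on the orthogonal complement. They also have the same $k$ and $a_1$. Counting paths of length $2$ and closed walks of length $4$ gives $\sum\mu(\mu-c_2)=0$, where $\mu$ runs over the orders of the $\mu$-graphs of $\Gamma'$. By Result \ref{NCC}, $\Gamma'$ is the Grassmann graph on the $(D+1)$-subspaces of $\mathbb F_q^{2D+1}$.

The set $\cB'$ has diameter at most $D-1$. So the annihilators of its members form an intersecting family of $D$-subspaces, of the same size as the family of all $D$-subspaces through a point. By the equality case of the Erd\H os--Ko--Rado theorem for vector spaces \cite{Tanaka}, it is such a family. Thus $\cB'$ consists of the $(D+1)$-subspaces of a hyperplane. By Chow's theorem \cite[Theorem~9.3.1]{BCN}, this identification comes from a semilinear map of $W$ onto that hyperplane. Then $C_S=\{x:x\cap W=S\}$, and $\Gamma$ is the twisted Grassmann graph by definition.\wbull

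By Propositions \ref{one}, \ref{bil} and \ref{twisted}, our sequence of counterexamples contains a graph as in (1), (2) or (3). This contradiction proves Theorem \ref{main}.

\end{document}
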